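\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Bunb}{\overline{\Bun}}
\newcommand{\CT}{\on{CT}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Wh}{\on{Wh}}
\newcommand{\Ver}{\on{Ver}}
\newcommand{\SL}{\on{SL}}
\newcommand{\ch}{\on{ch}}
\newcommand{\eu}{\on{eu}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Fqm}{{\mathbb F}_{q^m}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aa}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathsf E}
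\newcommand{\sk}{\mathsf k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\La}{\check\alpha}
\newcommand{\Lr}{\check\rho}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title{Theta sheaves and their Whittaker coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve over $\Fq$ and $G$ a simply connected almost simple group. We show that the unramified theta functions on the $n$-fold metaplectic cover of $G$ are trace functions of irreducible perverse sheaves on $\Bun_G$, and that their Whittaker coefficients are traces of Frobenius on pure cohomology groups. The dimensions of these groups are given by the Verlinde formula for all $G$ when $X=\PP^1$, and for all $X$ when $G=\SL_2$. In genus zero we identify the groups with conformal blocks of the Langlands dual Lie algebra.
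\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective curve over $\Fq$ and $G$ a simply connected almost simple group. The twisted Satake equivalence of Finkelberg and Lysenko \cite{FL} attaches a dual group $\check G_n$ to the $n$-fold metaplectic cover of $G$. The residues of Eisenstein series that correspond to the principal $\SL_2\to\check G_n$ are the theta functions of Kubota and Kazhdan--Patterson \cite{KP}. Whittaker models for covering groups are not unique, so Hecke theory in general leaves the Whittaker coefficients of a theta function undetermined. To describe them is an old problem, see \cite{P1,KP,H,P2}.

We prove that, for all $G$, $X$ and $n$, the theta functions come from irreducible perverse sheaves (Theorem~\ref{thm1}), and that the undetermined coefficients are traces of Frobenius on pure cohomology groups (Theorem~\ref{thm2}). This is an analogue of the Ramanujan conjecture for these coefficients. Theorem~\ref{thm3} computes the dimensions of the groups by the Verlinde formula, for all $G$ in genus zero and for $\SL_2$ in all genera. Examples follow its statement.

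Theta sheaves were constructed by Lysenko for the double cover of the symplectic group \cite{L1}, and for $G=\SL_2$, $X=\PP^1$ \cite{L3}. At the end of (\cite{L3}, Section~2) he asks whether they exist in general, and what their Fourier coefficients are. He also observes that a Whittaker coefficient of an Eisenstein series for $\SL_2$ resembles the spaces of \cite{BFS} related to conformal blocks. Patterson \cite{P2} relates theta coefficients over $\Fq(t)$ to Selberg sums, and Sawin \cite{Sa} describes multiple Dirichlet series by perverse sheaves. Quantum Langlands duality suggests that conformal blocks should appear here, but we do not use it.

Several of our tools are borrowed. The clean intertwining functors of Section~\ref{sec_gal} are those of Lusztig and Yun \cite{LY}. The use of Zastava spaces and local acyclicity in Section~\ref{sec_pure} follows Gaitsgory \cite{G}, Lysenko \cite{L4} and Campbell \cite{Ca}. For untwisted sheaves in characteristic zero, exactness of the first Whittaker coefficient is due to F\ae rgeman--Raskin \cite{FR} and Nadler--Taylor \cite{NT}.

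\section{Main result}

\subsection{Notations}
Let $\sk=\overline{\mathbb F}_q$, and let $g$ be the genus of $X$. The group $G$ is split, with opposite Borel subgroups $B=TN$, $B^-=TN^-$, Weyl group $W$ and longest element $w_0$. As in \cite{FL}, roots are denoted $\La$ and coroots $\alpha$, their half-sums are $\Lr$ and $\rho$, and $(\,,)$ is the invariant form with $(\alpha,\alpha)=2$ for short coroots. Let $Y=X_*(T)$, let $\Lambda\supset Y$ be the coweight lattice of the adjoint group, and set $\lambda^*=-w_0\lambda$. For dominant $\lambda\in\Lambda$ let $\ch_\lambda$ be the irreducible character of the dual Lie algebra $\check{\mathfrak g}$ with highest weight $\lambda$.

We assume that $q\equiv1 \bmod 4\check hn$, where $\check h$ is the dual Coxeter number, and that $X$ has a point and a square root of the canonical bundle $\Omega$ over $\Fq$. Fix a character $\chi$ of $\Fq^*$ of order $n$ and a nontrivial character $\psi$ of $\Fq$, with associated sheaves $L_\chi$, $L_\psi$. Identify $\overline{\mathbb Q}_\ell$ with $\CC$, and set $F\lan d\ran=F[d](d/2)$. We write $F\approx F'$ if $F$ and $F'$ differ by a one-dimensional Frobenius module of weight zero, and $\eu$ for the Euler characteristic.

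Let $\cD$ be a generator of the Picard group of $\Bun=\Bun_G$. A \emph{twisted} complex is a $(\Gm,L_\chi)$-equivariant complex on the punctured total space of $\cD$, or equivalently a complex on the corresponding $\mu_n$-gerbe. Its trace function is a genuine unramified function on the metaplectic group. The pull-backs of $\cD$ to $\Bun_B$ and $\Bun_{B^-}$ descend to $\Bun_T$. Scalar products of functions use the measure $1/|\on{Aut}|$.

Let $n_\alpha$ be the denominator of $(\alpha,\alpha)/2n$. By \cite{FL}, the group $\check G_n$ has roots $\alpha^\sharp=n_\alpha\alpha$ and weight lattice $Y^\sharp=\{\gamma\in Y\mid(\gamma,Y)\subset n\ZZ\}$. Write $Q^\sharp$ for its root lattice. For $\gamma\in Q^\sharp$ let $|\gamma|=\frac12\sum_{\alpha>0}\lan\gamma,\La\ran/n_\alpha$ be its height. The notation $\gamma\gg0$ means that all $\lan\gamma,\La_i\ran$ are large.

\subsection{Theta functions}
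A $T$-bundle $\cM$ has degree $\gamma$ if $\deg\cM^{\La}=\lan\gamma,\La\ran$ for all roots. For $\gamma\in Y$ we have the diagram $\Bun\stackrel{\fp}{\gets}\Bun^\gamma_{B^-}\stackrel{\fq}{\to}\Bun_T^\gamma$. Set
$$
\CT^\gamma(F)=\fq_!\fp^*F\,\lan\lan\gamma,2\Lr\ran\ran .
$$
To a local system $E$ on $X$ for the maximal torus of $\check G_n$, Lysenko \cite{L2} attaches a twisted Hecke eigensheaf on $\Bun_T$. Its component $\cE^\gamma$ of degree $\gamma\in Y^\sharp$ is a geometrically irreducible local system of rank $|Y/Y^\sharp|^g$. Call $E$ \emph{exceptional} if it comes from the centre of $\check G_n$. Fix such an $E$, normalize $\cE^\gamma$ to be perverse and pure of weight zero, and let $\varphi$ be the trace function of $\cE$. For $\gamma\in Q^\sharp$ set
$$
e^\gamma=\fp_!\fq^*\cE^\gamma\,\lan\lan\gamma,2\Lr\ran\ran,\qquad
\sE^\gamma=\bar\fp_*(\IC\otimes\cE^\gamma).
$$
Here $\bar\fp:\Bunb^\gamma_{B^-}\to\Bun$ is Drinfeld's compactification, and $\IC$ is the intermediate extension of the constant sheaf, twisted by the ratio of the pull-backs of $\cD$ from $\Bun$ and from $\Bun_T$. We normalize $\IC\otimes\cE^\gamma$ to be perverse of weight zero, so that $\sE^\gamma$ is pure of weight zero.

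Let $e(y)=\sum e^\gamma y^\gamma$ and $\sE(y)=\sum\sE^\gamma y^\gamma$ be the generating series of the trace functions, where $y\in\on{Hom}(Q^\sharp,\CC^*)$. Let $\zeta(u)=\sum_k|X^{(k)}(\Fq)|u^k$. We use the following known facts, over $\Fq$ and over its finite extensions.

(E1) (\cite{MW}, \cite{Ga2}, \cite{L3}.) The constant term $\CT^\gamma e(y)$ vanishes for $\gamma\notin Q^\sharp$. For $\gamma\in Q^\sharp$ it equals
$$
\varphi\cdot\sum_{w\in W}\epsilon_w\,q^{(g-1)(\ell(w_0)-\ell(w))}\,y^{w^{-1}\gamma}
\prod_{\alpha>0,\ w\alpha<0}\frac{\zeta(y^{\alpha^\sharp})}{\zeta(q^{-1}y^{\alpha^\sharp})},
$$
where $|\epsilon_w|=1$ and $\epsilon_1=1$.

(E2) (\cite{MW}.) The series $e(y)$ is rational and satisfies the functional equations corresponding to (E1). It is determined by its constant term, as are its residues. In particular, a scalar multiple of $e(y)$ is holomorphic wherever its constant term is.

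(E3) (\cite{KP}, \cite{Ga1}.) Let $y_0$ be the point with $y_0^{\alpha_i^\sharp}=q^{-1}$ for all $i$. The iterated residue of $e(y)$ at $y_0$ is square-integrable, and it generates at each place a representation with irreducible Jacquet module.

(E4) (\cite{L3}, Theorem~2.6.) Up to a constant power of $-q^{1/2}$, one has
$$
\sE(y)=\prod_{\alpha>0}\zeta(q^{-1}y^{\alpha^\sharp})\cdot e(y).
$$

The \emph{theta function} $\theta_E$ is the residue in (E3), normalized by $\CT^\gamma\theta_E=q^{|\gamma|}\varphi$ for $\gamma\in Q^\sharp$. The other cosets of $Q^\sharp$ in $Y^\sharp$ give the remaining unramified theta functions. Theorems~\ref{thm1} and~\ref{thm2} hold for them with the same proofs.

\subsection{Whittaker coefficients}
A \emph{Whittaker datum} consists of a $T$-bundle $\cL$, nonzero maps $s_i:\cL^{\La_i}\to\Omega$, and a trivialization of the line $\cD_\cL$. Its divisor $D=\sum\lambda_x\,x$ is defined by $\lan\lambda_x,\La_i\ran=\on{ord}_xs_i$. By abuse of notation we denote the datum by $D$. Let $V$ be the stack of $B$-bundles with underlying $T$-bundle $\cL$. The $s_i$ and Serre duality give a function $f:V\to\Aa^1$, and $\cD$ is trivialized over $V$. For a twisted complex $F$ on $\Bun$ set
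$$
\Wh_D(F)=\RG_c(V_\sk,\,F\otimes f^*L_\psi)\,\lan\dim V-\dim\Bun\ran .
$$
The trace of Frobenius on it is the normalized Whittaker coefficient of the trace function of $F$.

Call $\lambda\in\Lambda$ \emph{admissible} if $0<\lan\lambda+\rho,\La\ran<n_\alpha$ for all $\alpha>0$. Call $D$ admissible if $\lambda_x$ is admissible for every $x$. The admissible coefficients of $\theta_E$ are the essential ones: local relations express each of the others through them, or force it to vanish \cite{KP,Ga1}.

Set $h(D)=\sum_{\alpha>0}\dim H^0(X,\cL^{\La})$. It vanishes if every $s_i$ has more than $2g-2$ zeros, in particular whenever $g=0$. Finally, define the Verlinde number
$$
\Ver_g(D)=\frac{|\Lambda/Q^\sharp|^{g-1}}{|W|}\sum_t\ \prod_{x\in X(\sk)}\ch_{\lambda_x}(t)\prod_\alpha(1-t^\alpha)^{1-g}.
$$
Here $\alpha$ runs through all coroots, and $t$ through the characters of $\Lambda/Q^\sharp$ with $t^\alpha\neq1$ for all $\alpha$. Let $r$ be the largest value of $(\alpha,\alpha)/2$. If $r\mid n$, then $\Ver_g(D)$ is the dimension of the space of conformal blocks of $\check{\mathfrak g}$ with weights $\lambda_x$, at level $n/r-h^\vee(\check{\mathfrak g})$ \cite{Be}.

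\subsection{Main result}

\begin{thm}\label{thm1}
For every exceptional $E$ there is a geometrically irreducible twisted perverse sheaf $\Theta_E$ on $\Bun$, pure of weight zero, whose trace function over $\Fq$ and over each of its finite extensions is the theta function $\theta_E$.
\end{thm}

\begin{thm}\label{thm2}
Let $D$ be admissible. Then $H^j\Wh_D(\Theta_E)$ is pure of weight $j$, and it vanishes for $|j|>h(D)$. In particular, if $h(D)=0$, the normalized Whittaker coefficient of $\theta_E$ is a sum of $\dim H^0\Wh_D(\Theta_E)$ numbers of absolute value one.
\end{thm}

For $X=\PP^1$ there is only one exceptional $E$ over $\sk$, and we write $\Theta=\Theta_E$. Suppose that $\lambda_\infty=0$, and write $\nu=\sum\lambda_x=\sum\nu_i\alpha_i$ and $M=\sum\nu_i$. Let $C^\nu$ be the space of configurations of $M$ distinct points $w\in\Aa^1-\on{supp}D$, of which $\nu_i$ carry the colour $\alpha_w=\alpha_i$. Consider on it the function
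$$
\Phi=\prod_{\{w,w'\}}(w-w')^{(\alpha_w,\alpha_{w'})}\prod_{w,x}(w-x)^{-(\alpha_w,\lambda_x)},
$$
defined up to sign. Let $\mathcal S$ be the product of $\Phi^*L_\chi^{\pm1}$ and the sign local system of $\prod S_{\nu_i}$. The exponent $\pm1$ depends only on the choice of $\cD$.

\begin{thm}\label{thm3}
Let $D$ be admissible.

{\rm i)} If $X=\PP^1$, then $\dim H^0\Wh_D(\Theta)=\Ver_0(D)$.

{\rm ii)} If moreover $r\mid n$ and $\lambda_\infty=0$, then
$$
H^0\Wh_D(\Theta)\approx\on{Im}\big(H^M_c(C^\nu_\sk,\mathcal S)\to H^M(C^\nu_\sk,\mathcal S)\big)(M/2).
$$
The same image taken over $\CC$, with the local system of $\Phi^{-1/n}$, is the space of conformal blocks of $\check{\mathfrak g}$.

{\rm iii)} Let $G=\SL_2$, let $X$ be arbitrary, and let $\deg D>2g-2$. Summing over the exceptional $E$ over $\sk$ (there are $2^{2g}$ of them for $n$ even, and one for $n$ odd), one has
$$
\sum_E\dim H^0\Wh_D(\Theta_E)=\begin{cases}\Ver_g(D),& n\text{ even},\\ 2^{-g}\Ver_g(D),& n\text{ odd}.\end{cases}
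$$
\end{thm}

\noindent{\bf Examples.} For $G=\SL_2$ we take $D$ squarefree, of even degree $d>\max(0,2g-2)$.
\begin{itemize}
\item $G=\SL_2$, $n=3$: the dimension is $1$ in every genus, in agreement with Patterson's formula in cubic Gauss sums \cite{P1}.
\item $G=\SL_2$, $n=4$: the $2^{2g}$ dimensions add up to $2^{2g}\cdot2^{d/2-1}$.
\item $G=\SL_2$, $n=5$: the dimension is the Fibonacci number $F_{d-1}$ for $g=0$, and the Lucas number $L_d$ for $g=1$.
\item $G=\SL_k$, $n=k+1$, $X=\PP^1$: the level is one, and every admissible coefficient has absolute value $1$.
\item $G=E_8$, $n=32$, $X=\PP^1$: if $D$ consists of $2d>0$ points carrying the highest coroot, the dimension is $2^{d-1}$.
\end{itemize}

\begin{rem}
For general $G$ and $g$ we expect the sum in {\rm iii)} to equal $(|Y^\sharp/Q^\sharp|/|\Lambda/Y|)^g\Ver_g(D)$, and we expect $\Wh_D(\Theta_E)$ to lie in degree zero also when $h(D)>0$. We do not prove these two statements.
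\end{rem}

\section{Galleries}\label{sec_gal}

\subsection{Intertwining functors}
Fix $x\in X$, with local field $F_x$. The walls $\lan\cdot,\La\ran=j$, $j\in\ZZ$, cut $Y\otimes\mathbb R$ into alcoves. Call such a wall \emph{integral} if $n_\alpha\mid j$. Let $A_0$ be the fundamental alcove. Each wall of an alcove $A$ has a type $s$, which is a simple affine reflection, and $As$ denotes the alcove across that wall. The Iwahori subgroup $I_A$ contains the elements of the root subgroup of $\La$ whose valuation is at least $\lan a,\La\ran$, for $a\in A$.

Let $\pi:\Bun^I\to\Bun$ be the stack of bundles with a flag at $x$. We normalize $\pi^*$ to preserve perversity and weights. Each type $s$ defines a $\PP^1$-fibration of $\Bun^I$, whose fibres we call $s$-fibres.

The flag and $\cD$ define a $T\times\Gm$-torsor over $\Bun^I$. For $A=wA_0$ let $\on{D}_A$ be the category of complexes on this torsor that are equivariant against the character $w^{-1}(1\times\chi)$. This character is trivial on the affine coroot of type $s$ exactly when the $s$-wall of $A$ is integral. Let $T_s:\on{D}_A\to\on{D}_{As}$ be convolution with the standard sheaf of type $s$. Thus the stalk of $T_sF$ at a point is computed by $\RG_c\lan1\ran$ over the complement of that point in its $s$-fibre. The following properties are standard (\cite{LY}, Section~3).

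(T1) If the wall is not integral, the kernel of $T_s$ is clean. Then $T_s$ is an exact equivalence that preserves weights and commutes with duality, and $T_sT_s\approx\on{id}$. On functions it is unitary.

(T2) If the wall is integral and $F$ descends along the $s$-fibres, then $T_sF\approx F\lan-1\ran$. On functions $T_s$ has norm $q^{1/2}$, and the norm is attained only on functions that are constant along the $s$-fibres.

(T3) The braid relations hold up to $\approx$. Hence the composition along a closed gallery that crosses no integral wall is $\approx\on{id}$.

\subsection{Moving a Whittaker functional}
Let $D$ be a Whittaker datum, and trivialize $\cL$ near $x$. For an alcove $C$, let $V_C\to\Bun^I$ be the stack obtained from $V$ by using $N(F_x)\cap I_C$ as the level subgroup at $x$. The function $f$ is defined on $V_C$ exactly when $C$ lies in the chamber
$$
\mathcal C=\{a\mid\lan a+\lambda_x+\rho,\La_i\ran>0\ \text{ for all } i\}.
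$$
The $T\times\Gm$-torsor is trivial over $V_C$, since the central extension splits over $N(F_x)$. For $C\subset\mathcal C$ and $F\in\on{D}_A$ set
$$
\Wh_C(F)=\RG_c(V_C,F\otimes f^*L_\psi)\lan\dim V_C-\dim\Bun^I\ran .
$$
We have $V_{-A_0}=V$, so $\Wh_{-A_0}(\pi^*F)=\Wh_D(F)$.

\begin{lem}\label{lem_move}
Let $F\in\on{D}_A$ and $C\subset\mathcal C$.

{\rm a)} If $N(F_x)\cap I_{Cs}\subset N(F_x)\cap I_C$, then $\Wh_{Cs}(F)\approx\Wh_C(T_sF)$. This also holds for $f=0$ and any alcove $C$.

{\rm b)} Let the $s$-wall of $A$ be non-integral. If $Cs\subset\mathcal C$, then $\Wh_{Cs}(T_sF)\approx\Wh_C(F)$. Otherwise $\Wh_C(T_sF)\approx\Wh_C(F)$.
\end{lem}

\begin{proof}
In a), the fibre of $V_{Cs}\to V_C$ over a point is an orbit of one affine root subgroup. It maps isomorphically onto the complement of that point in its $s$-fibre, and this proves a). The first case of b) follows from a) and (T1).

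In the second case of b), $V_C$ is fibred into lines. Each is the complement of a point in an $s$-fibre, and $f$ is a nonconstant linear function along it. Now use the sheaf versions of the identities $\sum_b\psi(b)=0$ and $\sum_b\chi'(a-b)\psi(b)=\psi(a)\cdot(\text{Gauss sum})$ for $\chi'\ne1$.
\end{proof}

For dominant $\lambda\in Q^\sharp$, let $T_\lambda$ be the composition of the $T_s$ along a minimal gallery from $A_0$ to $A_0+\lambda$. This gallery crosses $2|\lambda|$ integral walls. Call a twisted complex $F$ on $\Bun_\sk$ \emph{periodic} if $T_\lambda\pi^*F\simeq\pi^*F[-2|\lambda|]$ for all such $\lambda$. By Lemma~\ref{lem_move}a) with $f=0$, the stalks of the constant terms of a periodic $F$ satisfy
\begin{equation}\label{eq_per}
\CT^{\gamma+\lambda}(F)_{\cM(\lambda x)}\simeq\CT^\gamma(F)_\cM[-2|\lambda|]\qquad(\gamma\in Y,\ \lambda\in Q^\sharp).
\end{equation}

\section{Proof of Theorem~\ref{thm1}}

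\subsection{The residue as a virtual sheaf}
A class in the Grothendieck group of mixed complexes is determined by its trace functions over all $\Fqm$. On a quasi-compact open $U\subset\Bun$, after extending $\Fq$, it can be written as $\sum m_b[b]$. Here the $b$ are geometrically irreducible and geometrically distinct perverse sheaves of weight zero, and the $m_b$ are virtual Frobenius modules. If $m_b\neq0$ we call $b$ a \emph{constituent}, and we identify it with its intermediate extension to $\Bun$. For a pure complex of weight zero, the part of weight $j$ is $\pm[{}^pH^j]$, so nothing cancels. By Deligne's theorem, the trace functions over $\Fqm$ satisfy
\begin{equation}\label{eq_orth}
\lan b,b'\ran_U=\delta_{bb'}+O(q^{-m/2})\qquad(m\to\infty).
\end{equation}

\begin{lem}\label{lem_R}
There is a class $R$ on $\Bun$ whose trace function over each $\Fqm$ is a nonzero multiple of $\theta_E$, with the following properties. Each constituent of $R$ is a constituent of $\sE^\gamma$ for $\gamma\gg0$. If $U$ is quasi-compact, $R|_U\ne0$ and $\gamma\gg0$, then all constituents of the top perverse cohomology of $\sE^\gamma|_U$ are constituents of $R$.
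\end{lem}

\begin{proof}
Consider the following series with coefficients in the Grothendieck group:
$$
P(y)=\sE(y)\prod_{\alpha>0}(1-qy^{\alpha^\sharp})(1-y^{\alpha^\sharp})(1-q^{-1}y^{\alpha^\sharp}).
$$
By (E1), (E2) and (E4), its trace function over each $\Fqm$ is holomorphic in $y$. It satisfies $P(y)=c\,y^\beta P(w_0y)$ with $\beta$ independent of $m$. On $U$, the exponents of $P$ lie in a translate of the positive cone that is independent of $m$. By the functional equation they lie in a bounded set independent of $m$. So $P|_U$ is a Laurent polynomial over the Grothendieck group. Set $R=P(y_0)$. Its trace function is a nonzero multiple of the residue.

Now substitute $y=y_0z$. The factors of the denominator become $1-z^{\alpha_i^\sharp}$, once for each $i$, and $1-q^{-j}z^{\alpha^\sharp}$ with $j\ge1$. Therefore, as $\gamma\to\infty$ in the above sense, $q^{-|\gamma|}[\sE^\gamma]$ converges to $R/\prod(1-q^{-j})$ on $U$. This means that the weights of the difference tend to $-\infty$. Both assertions follow.
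\end{proof}

\begin{lem}\label{lem_per}
If $b$ is a constituent of $R$, then $b$ and $\DD b$ are periodic.
\end{lem}

\begin{proof}
On Iwahori-fixed vectors $T_\lambda$ is a standard Hecke operator. These vectors inject into the Jacquet module, on which $T_\lambda$ acts through a central element of the covering torus. So by (E3), $\pi^*\theta_E$ is an eigenvector of $T_\lambda$. By Lemma~\ref{lem_move}a) and the formula for $\CT\theta_E$, the eigenvalue has absolute value $q^{|\lambda|}$. By (T1) and (T2), this is the product of the norms of the factors of $T_\lambda$. As $\theta_E$ is square-integrable, each factor attains its norm.

Consider a step $s$ of the gallery that crosses an integral wall, and let $T'$ be the composition of the non-integral steps preceding it. By (T2) and induction along the gallery, $T'\pi^*\theta_E$ is constant along the $s$-fibres. This holds over every $\Fqm$, so all constituents of $T'\pi^*R$ descend along the $s$-fibres. The functor $T'\pi^*$ takes distinct irreducible perverse sheaves to distinct irreducible ones. Hence $T'\pi^*b$ descends.

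It follows that each integral step of $T_\lambda$ acts on $\pi^*b$ as $[-1]$. The remaining steps form the gallery obtained by folding along the integral walls. It is closed, because $\lambda\in Q^\sharp$. So $b$ is periodic by (T3). The descent conditions are preserved by $\DD$, so $\DD b$ is periodic as well.
\end{proof}

\subsection{Constant terms}
Call $\gamma\in Y$ \emph{deep} if $\lan\gamma,\La_i\ran>\max(0,2g-2)$ for all $i$. Then $\fp$ is smooth, and $\fq$ is a fibration into affine spaces. The group $2\rho(\Gm)$ contracts it onto its zero section $i$. By the contraction principle, $\fq_!\fp^*F=i^!\fp^*F$. Since $\fq_!$ does not raise weights and $i^!$ does not lower them, $\CT^\gamma$ preserves purity.

In degree $w_0\gamma$ the map $\fq$ is a unipotent gerbe, so $\CT^{w_0\gamma}$ is a shift of the restriction to $\Bun_T$. The unipotent group has dimension $\lan\gamma,2\Lr\ran+(1-g)\ell(w_0)$, which is also the relative dimension of $\fp$ in degree $\gamma$. Hence
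\begin{equation}\label{eq_dual}
\DD\CT^\gamma(F)\simeq w_0^*\CT^{w_0\gamma}(\DD F)\qquad(\gamma\text{ deep}).
\end{equation}

\begin{lem}\label{lem_CT}
Let $b$ be a constituent of $R$. There are vector spaces $M_j$, with $M_j\ne0$ for some $j\ge0$, such that over $\sk$ one has
$$
\CT^\gamma(b)\simeq\bigoplus_j\cE^\gamma\otimes M_j[-2|\gamma|-j]
$$
for all deep $\gamma\in Q^\sharp$. For $\gamma\notin Q^\sharp$ one has $\CT^\gamma(b)=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem_R} and the decomposition theorem, a shift of $b$ is a direct summand of some $\sE^{\gamma'}$. For deep $\gamma$ the complex $\CT^\gamma(\sE^{\gamma'})$ is pure. By (E1) and (E4), its class is a multiple of $[\cE^\gamma]$ if $\gamma\in Q^\sharp$, and is zero otherwise. Together with \eqref{eq_per}, this gives the stated form of $\CT^\gamma(b)$.

Suppose that all $M_j$ vanish. Then by \eqref{eq_dual} and \eqref{eq_per}, all constant terms of $\DD b$ vanish. That is, $\fq_*\fp^!b=0$ in every degree. Stratify $\Bunb_{B^-}^{\gamma'}$ by the defect. Each stratum is a product of a space of coloured divisors and a component of $\Bun_{B^-}$. The cohomology sheaves of $\IC\otimes\cE$ on it descend along $\fq$. By adjunction $\on{Ext}^*(\sE^{\gamma'},b)=0$, a contradiction.

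So the set $J(b)=\{j\mid M_j\neq0\}$ is nonempty. By \eqref{eq_dual} and \eqref{eq_per}, $J(\DD b)=-J(b)$. The trace function of $\DD b$ is the complex conjugate of that of $b$. As the constant terms are pure, this gives $J(\DD b)=J(b)$. Hence $\max J(b)\ge0$.
\end{proof}

\subsection{End of the proof}
Fix $\gamma\gg0$ in $Q^\sharp$. The complex $e^\gamma$ has quasi-compact support. We compute $\lan e^\gamma,e^\gamma\ran=\lan\cE^\gamma,\CT^\gamma e^\gamma\ran$ by (E1). The highest weight comes from $w=w_0$, through the factors $(1-qy^{\alpha_i^\sharp})^{-1}$ and the coefficient of $y^{\gamma-w_0\gamma}$. Over $\Fqm$ we get
$$
\lan e^\gamma,e^\gamma\ran=q^{2m|\gamma|}\big(1+O(q^{-m/2})\big).
$$
By \eqref{eq_orth}, the class $[e^\gamma]$ has weights at most $2|\gamma|$. Its part of weight $2|\gamma|$ is, up to sign, a single constituent $b_0$ tensored with a one-dimensional Frobenius module.

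Let $b$ be a constituent of $R$, and let $j=\max J(b)\ge0$. By Lemma~\ref{lem_CT}, the virtual module with traces $\lan e^\gamma,b\ran=\lan\cE^\gamma,\CT^\gamma b\ran$ has highest weight exactly $2|\gamma|+j$. By \eqref{eq_orth}, this forces $j=0$, $b=b_0$ and $\dim M_0=1$. By the symmetry of $J(b)$, all other $M_j$ vanish.

So $b_0$ is the only constituent of $R$. It is therefore defined over $\Fq$, and its trace function is proportional to $\theta_E$. Twist it so that Frobenius acts trivially on $M_0$. The resulting sheaf $\Theta_E$ has the same constant term as $\theta_E$ over every $\Fqm$. Theorem~\ref{thm1} is proved.

\begin{rem}
Let $V^\lambda$ be the irreducible representation of $\check G_n$ with highest weight $\lambda\in Q^\sharp$. By \cite{L3}, Theorem~2.2, the corresponding Hecke functor multiplies $\sE(y)$, and hence $R$, by the character of $V^\lambda$. By purity, it sends $\Theta_E$ to $\bigoplus_\mu V^\lambda(\mu)\otimes\Theta_E[2|\mu|]$ over $\sk$. This is the Hecke property for the principal $\SL_2$ of Arthur.
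\end{rem}

\section{Proof of Theorem~\ref{thm2}}\label{sec_pure}

\subsection{Zastava spaces}
We recall some material from \cite{BFGM,G,L4}. Let $j:V\to\bar V$ be Drinfeld's compactification, and let $\cW=j_!f^*L_\psi$, viewed as a $\chi^{-1}$-twisted sheaf. Let
$$
\bar Z^\nu\subset\bar V\times_{\Bun}\Bunb^\gamma_{B^-},\qquad\nu=\gamma-\deg\cL,
$$
be the open locus where the two generalized reductions are generically transversal. It is a projective scheme, and it is empty unless $\nu\ge0$. The $T$-bundle of the $B^-$-reduction is $\cL(c)$, for a coloured divisor $c$ of degree $\nu$.

Let $Z^\nu\subset Z^\nu_+\subset\bar Z^\nu$ be the open loci where, respectively, both reductions and the $B^-$-reduction have no defect. The scheme $Z^\nu$ is smooth of dimension $\lan\nu,2\Lr\ran$. These spaces, together with $f$ and $\cD$, are \'etale local on $X$ and factorize over disjoint divisors $c$.

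On $Z^\nu$ the two reductions identify $\cD_\cL$ with $\cD_{\cL(c)}$. When $c$ is restricted to lie in $\Aa^1$, this identification is an invertible function $\mathsf F$ on the corresponding scheme $Z^\nu(\Aa^1)$, defined up to a constant. Set $\cG=f^*L_\psi\otimes\mathsf F^*L_\chi$.

\subsection{The projective line}
In this subsection $X=\PP^1$, with coordinate $t$, and $x=\infty$. Let $\Delta$ be the extension by zero of the twisted rank one perverse sheaf of weight zero on the locus of trivial bundles.

\begin{prop}\label{prop_P1}
Suppose $\lambda_\infty$ is admissible, and set $\nu=\sum_{z\neq\infty}\lambda_z-\lambda_\infty^*$. Then
$$
\Wh_D(\Delta)\approx\RG_c(Z^\nu(\Aa^1),\cG)\lan\dim Z^\nu\ran .
$$
\end{prop}

\begin{proof}
Let $\Gamma=G(\sk[t])$. The points of $\Bun^I=\Gamma\backslash G(F_\infty)/I$ are indexed by the dominant alcoves $A$. The automorphism group of the point $A$ is $T\cdot(N^-[t]\cap I_A)$. Let $\Delta_A\in\on{D}_A$ be the extension by zero of the rank one perverse sheaf of weight zero at this point. Thus $\pi^*\Delta=\Delta_{A_0}$.

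For a non-integral wall one has $T_s\Delta_A\approx\Delta_{As}$. Indeed, by (T1) we may assume that $As$ is farther from the origin than $A$. An $s$-fibre then consists of one point of type $As$ and a line of type $A$, on which $\Delta_A$ is constant. A nontrivial Kummer sheaf on a punctured line has no cohomology, so $T_s\Delta_A$ is supported at the point.

Set $\mu=\lambda_\infty^*$. Take a minimal gallery from $A_0$ to $\mu+\rho-A_0$. It crosses no integral wall, because $\mu$ is admissible. Its image under $w_0$ is a gallery of the same type from $-A_0$ to $C=-\lambda_\infty-\rho+A_0$, and this image lies in $\mathcal C$. Then continue the first gallery around the vertex $\mu+\rho$, up to $A=\mu+\rho+A_0$. The walls through this vertex are non-integral, and their types are those of the walls of $C$ lying on the boundary of $\mathcal C$. The two cases of Lemma~\ref{lem_move}b) give $\Wh_D(\Delta)\approx\Wh_C(\Delta_A)$.

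Taking into account the degree of $\cL$, the alcove $C$ is the translate of $A$ by $\nu$. So the preimage in $V_C$ of the point $A$ is
$$
N[t]\backslash\big(\Gamma\cap N(F_\infty)\,t^{-\nu}I_A\big)/T\cdot(N^-[t]\cap I_A).
$$
Use the Iwahori decomposition of $I_A$ and the equality $N^-(F_\infty)=(N^-(F_\infty)\cap I_A)\,N^-[t]$. They identify this preimage with the set of elements of $N[t]\backslash\Gamma/N^-[t]$ whose principal minors are monic of degrees prescribed by $\nu$. This is $Z^\nu(\Aa^1)$. The trivializations of $\cD$ used for $V_C$ and for $\Delta_A$ come from $N$ and $N^-$ respectively, so their ratio is $\mathsf F$. Finally, $\dim V_C$ minus the codimension of the point $A$ equals $\lan\nu,2\Lr\ran$, which gives the shift.
\end{proof}

\begin{lem}\label{lem_van}
Let $\lambda$ be admissible, and let $\mu<\lambda$ be dominant. For $s_i=t^{\lan\lambda,\La_i\ran}dt$ one has $\RG_c(Z^{\lambda-\mu}(\Aa^1),\cG)=0$.
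\end{lem}

\begin{proof}
The weight $\mu+\rho$ lies in the convex hull of $W(\lambda+\rho)$, so $\mu$ and $\mu^*$ are admissible. By Proposition~\ref{prop_P1}, the complex in question is a shift of $\Wh_D(\Delta)$ for $D=\lambda\cdot0+\mu^*\cdot\infty$. Apply the automorphism $t\mapsto t^{-1}$ and use Proposition~\ref{prop_P1} again. We obtain the cohomology of $Z^{\mu^*-\lambda^*}(\Aa^1)$, which is empty.
\end{proof}

\subsection{Cleanness}
We return to an arbitrary curve.

\begin{prop}\label{prop_clean}
If $D$ is admissible, then $\cW\to j_*j^*\cW$ is an isomorphism.
\end{prop}

\begin{proof}
The complex $j_*j^*\cW$ is Whittaker-equivariant. We use the standard consequence of this (\cite{FGV}, Lemma~6.2.8; for twisted sheaves see \cite{G,L4}): on the locus of defect $\xi=\sum\nu_z\,z$ all its stalks are isomorphic, and they vanish unless every $\lambda_z-\nu_z$ is dominant. So let $\xi\ne0$ satisfy this condition.

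Take the point of $Z_+$ with $c=\xi$ and defect $\xi$. By factorization, add to it a general point of $Z^{\nu'}$ with $\nu'\gg0$. Near the resulting point the map $Z_+\to\bar V$ is smooth. So the stalk we want is a tensor product of local factors, one for each $z$. Each factor is the stalk of $j_*\cG$, with $\chi$ possibly inverted, at the vertex of $Z^{\nu_z}_+(\Aa^1)$, for $s_i=t^{\lan\lambda_z,\La_i\ran}dt$.

The scheme $Z_+^{\nu_z}(\Aa^1)$ is the affine scheme of based quasi-maps. Its coordinates are the non-leading coefficients of the Pl\"ucker polynomials. Let $\Gm$ act by dilation of $t$, combined with the cocharacter $\lambda_z+\rho$ so that $f$ is preserved. A coordinate of codegree $k\ge1$, whose $T$-weight differs from the extreme one by a sum of positive roots $\check\beta$, then has weight
$$
k+\lan\lambda_z-\nu_z+\rho,\check\beta\ran>0 .
$$
So the action contracts everything to the vertex. The unit $\mathsf F$ is homogeneous, so $j_*\cG$ is monodromic. Its stalk at the vertex is therefore $\RG(Z^{\nu_z}(\Aa^1),\cG)$. For $\nu_z\ne0$ this vanishes, by duality and Lemma~\ref{lem_van} applied to the inverse characters.
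\end{proof}

\subsection{Coefficients of Eisenstein series}
Away from its defect, a point of $\Bunb_{B^-}$ is an ordinary $B^-$-bundle, and it can be modified there as such. Such modifications preserve the defect. They also preserve the line bundle used to twist $\IC$, together with its trivialization on the open stratum. Hence they preserve $\IC$.

\begin{lem}\label{lem_ULA}
Consider a point of $\Bunb_{B^-}$ whose saturated reduction satisfies $H^1(X,\mathfrak g/\mathfrak b^-)=0$. Near it, locally in the smooth topology and compatibly with the maps to $\Bun$, the pair $(\Bunb_{B^-},\IC)$ has the form $(\Bun\times S,\ \overline{\mathbb Q}_\ell\boxtimes\IC_S)$ up to a shift.
\end{lem}

\begin{proof}
Let $S$ be a smooth chart of $\Bunb_{B^-}$ at the point. Use two kinds of modifications away from the defect. The first is regluing by $N^-(F_x)$. The second, after choosing a local reduction to $T$, is twisting by $\mu\cdot(a-x')$, where $\mu\in Y$ and the point $a$ varies near $x'$.

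Finitely many of these form a family with a smooth base $A$ whose tangent space surjects onto $H^1(X,\mathfrak b^-)$. By the hypothesis it surjects onto $H^1(X,\mathfrak g)$. Near the given point, both $A\times S\to\Bunb_{B^-}$ and $A\times S\to\Bun\times S$ are therefore smooth. The pull-back of $\IC$ to $A\times S$ is the pull-back of $\IC_S$.
\end{proof}

\begin{prop}\label{prop_Eis}
If $D$ is admissible, then $\Wh_D(\sE^\gamma)$ is pure of weight zero, and its cohomological degrees are symmetric about zero.
\end{prop}

\begin{proof}
By base change, $\Wh_D(\sE^\gamma)$ is the compactly supported cohomology of $V\times_{\Bun}\Bunb^\gamma_{B^-}$ with coefficients in $f^*L_\psi\otimes\IC\otimes\cE$.

We first show that the non-transversal locus does not contribute. Stratify it so that on each stratum there is a point $x$ near which there is no defect and the relative position of the two reductions is constant. Near $x$ the intersection $H$ of the two unipotent radicals contains a simple root subgroup of $B$. Choose a subgroup $H'\subset H(F_x)$ that contains $H(\mathcal O_x)$ with finite codimension and on which the Whittaker character is nontrivial. Regluing by $H'$ fibres the stratum into affine spaces. Along them $\IC\otimes\cE$ is constant and $f^*L_\psi$ is a nontrivial character sheaf. So the cohomology of the stratum vanishes.

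Thus $\Wh_D(\sE^\gamma)=\RG(\bar Z^\nu,K)$, where $K$ is a shift of $\cW\otimes\IC\otimes\cE$. Our normalizations make $K|_{Z^\nu}$ perverse of weight zero. We claim that $K$ is the intermediate extension of $K|_{Z^\nu}$.

The claim is local. Adding a general point of $Z^{\nu'}$ by factorization modifies the $B^-$-bundle away from the defect, so it changes $K$ only by a shifted local system. Taking $\nu'\gg0$, we may assume that Lemma~\ref{lem_ULA} applies. Then $K$ is locally $\cW\boxtimes\IC_S$ on $\bar V\times S$, and the claim follows from Proposition~\ref{prop_clean}.

Since $\bar Z^\nu$ is projective, $\RG(\bar Z^\nu,K)$ is pure. Its dual is the same complex for the inverse characters. That complex has the complex conjugate traces, and hence the same weights. This gives the symmetry.
\end{proof}

\subsection{End of the proof}
Set $h=h(D)$. The stack $V$ is an iterated torsor under the vector stacks $H^1(X,\cL^{\La})/H^0(X,\cL^{\La})$. So it receives a smooth surjection from an affine space $A$, whose fibres are affine spaces of dimension $h$. Therefore
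$$
\Wh_D(F)=\RG_c\big(A,F\otimes f^*L_\psi\,\lan\dim A-\dim\Bun\ran\big)\lan h\ran .
$$
The map $A\to\Bun$ is locally a regular closed immersion followed by a smooth map. So the shifted pull-back in this formula is left exact for the perverse $t$-structure. By Artin's vanishing theorem, $\Wh_D(F)$ lies in degrees $\ge-h$ for every perverse $F$.

Choose a quasi-compact open $U$ that contains the image of $V$ and meets the support of $\Theta_E$. Take $\gamma\gg0$. By relative hard Lefschetz, the perverse degrees of $\sE^\gamma|_U$ lie in an interval $[-a,a]$ with ${}^pH^a\neq0$. By Lemma~\ref{lem_R} and the decomposition theorem, $\Theta_E[-a]$ is a direct summand of $\sE^\gamma|_U$ over $\sk$. So $H^j\Wh_D(\Theta_E)$, twisted by a character of weight $a$, is a subquotient of $H^{a+j}\Wh_D(\sE^\gamma)$. By Proposition~\ref{prop_Eis}, $H^j\Wh_D(\Theta_E)$ is pure of weight $j$.

By the previous bound, $\Wh_D(\sE^\gamma)$ lies in degrees $\ge-a-h$. By Proposition~\ref{prop_Eis} it also lies in degrees $\le a+h$. Hence $\Wh_D(\Theta_E)$ lies in degrees between $-h$ and $h$. Theorem~\ref{thm2} is proved.

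\section{Proof of Theorem~\ref{thm3}}

In all three parts $h(D)=0$, so the dimensions are Euler characteristics. We may extend $\Fq$ when computing them. We use two known facts. First, tensoring a sheaf with a rank one local system of order prime to $q$ does not change its Euler characteristic (Deligne, see \cite{I}). Second, for untwisted sums we have the Casselman--Shalika formula \cite{CS}. If $Z^\nu_x$ is the fibre of $Z^\nu$ over $c=\nu x$, and $q_x$ is the order of the residue field, it reads
\begin{equation}\label{eq_CS}
\sum_\nu q_x^{-\lan\nu,\Lr\ran}e^{-\nu}\sum_{Z^\nu_x}\psi(f)=e^{-\lambda_x}\ch_{\lambda_x}\prod_{\alpha>0}(1-q_x^{-1}e^{-\alpha}).
\end{equation}

\subsection{Genus zero}
Let $X=\PP^1$. The points of $\Bun$ are the bundles $\mathcal O(\gamma)$ with $\gamma$ antidominant. For such $\gamma$ the map $\fq$ is a unipotent gerbe, so $\CT^\gamma$ computes the stalk at $\mathcal O(\gamma)$ up to an even shift. By Lemma~\ref{lem_CT} and \eqref{eq_per}, the stalk of $\Theta$ vanishes for $\gamma\notin Q^\sharp$. For $\gamma\in Q^\sharp$ it has rank one, and the parity of its degree does not depend on $\gamma$. In particular, $\Theta$ is the intermediate extension from the locus of trivial bundles.

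Let $V_\gamma\subset V$ be the preimage of $\mathcal O(\gamma)$. On it $\Theta$ is geometrically a shifted rank one local system of order dividing $n$. Also $\dim V\equiv\ell(w_0)\bmod 2$. Hence
$$
\dim H^0\Wh_D(\Theta)=(-1)^{\ell(w_0)}\sum_{\gamma\in Q^\sharp\text{ antidominant}}\eu_c(V_\gamma,f^*L_\psi).
$$
The map $\fp$ has image $\mathcal O(\gamma)$. Its fibre is the flag variety of a Levi subgroup, and has Euler characteristic $|W_\gamma|$, the order of the stabilizer of $\gamma$. The first step in the proof of Proposition~\ref{prop_Eis}, taken with $n=1$, gives
$$
|W_\gamma|\,\eu_c(V_\gamma,f^*L_\psi)=\eu_c(Z^{\gamma-\deg\cL},f^*L_\psi).
$$
Multiply \eqref{eq_CS} over all points of $\PP^1$. The trace of Frobenius on the right-hand side is then a Laurent polynomial in $q$, and its value at $q=1$ is the Euler characteristic. As $-\deg\cL=\sum\lambda_x+2\rho$, this value is the coefficient of $e^{-\gamma}$ in
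$$
\prod_x\ch_{\lambda_x}\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2})^2=(-1)^{\ell(w_0)}\prod_x\ch_{\lambda_x}\prod_\alpha(1-e^\alpha).
$$
So the dimension is $|W|^{-1}$ times the sum, over all $\gamma\in Q^\sharp$, of the coefficients of $e^\gamma$ in $\prod\ch_{\lambda_x}\prod(1-e^\alpha)$. By orthogonality of the characters of $\Lambda/Q^\sharp$, this is $\Ver_0(D)$. Part i) is proved.

\subsection{Conformal blocks}
Now let $r\mid n$ and $\lambda_\infty=0$. The preimage $Z^\circ\subset Z^\nu(\Aa^1)$ of $C^\nu$ is a fibration into tori, with one coordinate $y_w$ for each point $w$. Write $s_i=m_i(t)dt$, and let $i(w)$ be the colour of $w$. By (\cite{BDF}, Theorem~1.6, parts (2) and (5)) one has $f=\sum_wm_{i(w)}(w)\,y_w$, and, up to a constant,
$$
\mathsf F^{\pm1}=\prod_wy_w^{(\alpha_w,\alpha_w)/2}\prod_{\{w,w'\}}(w-w')^{(\alpha_w,\alpha_{w'})}.
$$
These identities are proved there over $\CC$. They concern functions on schemes that are smooth over $\ZZ$, so they hold over $\Fq$. Integration over each $y_w$ gives a Gauss sum in odd degree. Hence
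$$
\RG_c(Z^\circ,\cG)\lan2M\ran\approx\RG_c(C^\nu,\mathcal S)\lan M\ran .
$$

The fibre of the map $\Delta\to\Theta$ has weights $\le-1$. The same holds for the fibre of the map to $\cG\lan2M\ran$ from the extension by zero of its restriction to $Z^\circ$. So both maps are injective on the weight zero part of $H^0_c$. By Proposition~\ref{prop_P1}, the weight zero part of $H^M_c(C^\nu,\mathcal S)(M/2)$ embeds into $H^0\Wh_D(\Theta)$, up to $\approx$. The image $\mathcal V$ of $H^M_c\to H^M$ is a pure quotient of this part. So $\mathcal V(M/2)$ is a subquotient of $H^0\Wh_D(\Theta)$, up to $\approx$.

The dimension of $\mathcal V$ is the same over $\sk$ and over $\CC$. Indeed, $\mathcal S$ is tame, and the moduli spaces of stable rational curves give a compactification of the ordered configuration space with relative normal crossings. The dimension does not depend on the primitive character $\chi$, by Galois conjugation.

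Over $\CC$, Belkale \cite{B} proves that the Schechtman--Varchenko map \cite{SV} embeds the conformal blocks into the space of square-integrable antisymmetric holomorphic $M$-forms with values in the local system of $\Phi^{-1/n}$; see also \cite{BFM}. Such forms extend to a smooth compactification of the cyclic cover, so they embed into $\mathcal V$. Therefore $\dim\mathcal V\ge\Ver_0(D)$. By part i), all these inequalities are equalities. Part ii) is proved.

\subsection{Rank one}
Let $G=\SL_2$, so that $Y=\ZZ$ and $Q^\sharp=n\ZZ$. Write $y$ for $y^{\alpha^\sharp}$. We ignore the constant power of $-q^{1/2}$ in (E4), and let $U$ be a quasi-compact open containing the image of $V$. By (E1) and (E4),
$$
\CT^{jn}\sE(y)=\varphi\cdot\big(q^{g-1}\zeta(q^{-1}y)\,y^j+\epsilon\,\zeta(y)\,y^{-j}\big).
$$
Here $\epsilon=1$, because $\lan e^\gamma,e^\gamma\ran>0$. So the poles at $y=1$ cancel, and by (E2) the residues at $y=q^{\pm1}$ are multiples of $\theta_E$.

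The sheaf $\cE^\gamma\otimes\DD\cE^\gamma$ is a sum of rank one local systems, exactly one of which is trivial. Hence the square of the norm of $\varphi$ on one component is $\kappa=q^{1-g}|\on{Pic}^0(\Fq)|/(q-1)$. Computing the two residues, we find on $U$
$$
\sE^{jn}=(q^j-q^{2g-2-j})\,\kappa\,\theta_E\qquad(j\gg0).
$$

For the other eigenfunctions on $\Bun_T$, formulas (E1) and (E4) hold with $\zeta$ replaced by a polynomial $L$-function. The argument of Lemma~\ref{lem_R} shows that their series $\sE^{jn}$ vanish on $U$ for $j\gg0$, uniformly in the field of constants.

For $\cM\in\Bun_T^{jn}$, let $\sE_\cM$ be the direct image of the restriction of $\IC$ to the locus where the $T$-bundle is isomorphic to $\cM$. Expand the genuine function supported at $\cM$ in eigenfunctions. We get on $U$, for $j\gg0$,
$$
\sE_\cM=\frac{q^j-q^{2g-2-j}}{q-1}\sum_E\overline{\varphi_E(\cM)}\,\theta_E .
$$
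This holds over all finite extensions, so it is an identity of classes. Let $\delta$ denote the sum of dimensions in iii). Then
\begin{equation}\label{eq_slope}
\eu\Wh_D(\sE_\cM)=\pm(2j+2-2g)\,|Y/Y^\sharp|^g\,\delta .
\end{equation}

We now compute the left-hand side for general $\cM$. By \cite{L3}, $\IC$ is supported on the defects of the form $nc'$ with $c'\in X^{(k)}$. There it has rank one, in degrees of constant parity. Remove the twists and apply \eqref{eq_CS}. At the points of $D$ we get the factors $1+z+\dots+z^{\lambda_x}$, where the variable $z$ counts the degree $\nu$. Apart from these, we get $(-1)^a$ times the Euler characteristic of the $(\mathrm{sign}\boxtimes1)$-isotypic part, under $S_a\times S_k$, of the cohomology of a general fibre of
$$
X^a\times X^k\to\on{Pic},\qquad(x_i,x'_l)\mapsto\textstyle\sum x_i+n\sum x'_l .
$$
This term carries the monomial $z^{a+nk}$.

A general fibre is smooth, since the critical values lie in a subvariety of dimension at most $g-1$. So we may lift it to characteristic zero and use the Lefschetz formula. The fixed locus of a permutation with $l$ cycles is a general fibre of a map $X^l\to\on{Pic}$ of the form $\sum m_ix_i$. Its normal bundle is trivial, so its Euler characteristic is
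$$
(2-2g)^{l-g}\,g!\sum_{|J|=g}\prod_{i\in J}m_i^2 .
$$
Summing over cycle types by the exponential formula, we find that $\pm\eu\Wh_D(\sE_\cM)$ is the coefficient of $z^{jn-\deg\cL}$ in
$$
\prod_x(1+z+\dots+z^{\lambda_x})\cdot\Big(\frac{1-z^n}{1-z}\Big)^{2g-2}\Big(\frac{n^2z^n}{(1-z^n)^2}-\frac{z}{(1-z)^2}\Big)^g .
$$
This function is regular at $z=1$, and it has at most double poles at the other $n$-th roots of unity. We have $-2\deg\cL=\deg D+2-2g$. So for large $j$ the coefficient is linear in $j$, with slope
$$
\pm n^{2g-1}\sum_{z^n=1,\ z\neq1}\ \prod_x\ch_{\lambda_x}(z^{1/2})\,|1-z|^{2-2g}=\pm2^{1-g}n^g\,\Ver_g(D).
$$
Comparing with \eqref{eq_slope}, we get $\delta=(n/2)^g\,|Y/Y^\sharp|^{-g}\Ver_g(D)$. Finally, $|Y/Y^\sharp|$ equals $n/2$ for even $n$, and $n$ for odd $n$. Theorem~\ref{thm3} is proved.

\end{document}
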